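\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide}

\title{Positive closed currents of zero self-intersection are laminar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\cv}{\rightarrow}
\newcommand{\fr}{\partial}
\newcommand{\om}{\Omega}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\cd}{\cc^2}
\newcommand{\pd}{{\mathbb{P}^2}}
\newcommand{\m}{{\bf M}}
\newcommand{\qq}{\mathcal{Q}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\ii}{\mathcal{I}}
\newcommand{\reg}{\mathcal{R}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\newtheorem{prop}{Proposition}[section]
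\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rmk}[prop]{Remark}

\newenvironment{pf}{\noindent {\bf Proof:} }{\hfill $\square$\medskip}

\begin{document}

\begin{abstract}
We prove that on a compact complex surface, a positive closed current which gives no mass to curves and whose cohomology class has square zero is laminar and strongly approximable. No regularity is assumed. The same is true when the self-intersection is accounted for by a summable family of Lelong numbers, which gives a numerical criterion on $\pd$. On a K3 surface, every nef class of square zero contains a laminar current whose leaves are entire curves, and these are Zariski dense if the class is positive on all curves.
\end{abstract}

\maketitle

\section{Introduction}

A positive current on a complex surface is {\sl laminar} if it is an integral of holomorphic disks that do not cross. This notion, due to Bedford, Lyubich and Smillie \cite{bls}, is most useful in a quantitative form. A laminar current is {\sl strongly approximable} if disks of size $r$ account for all of its mass but $O(r^2)$. R.~Dujardin showed that such currents intersect geometrically when their potentials are continuous \cite{isect}, and that in the projective setting their disks continue analytically into the leaves of a weak measured lamination \cite{struct}.

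The standard way to prove that a current $T$ is laminar is to exhibit it as a limit of curves of controlled topology \cite{bls, ca, lamin, dt}. Such curves are usually supplied by a dynamical system, and one would like instead to read laminarity on $T$ itself. There is a natural candidate for a criterion. A diffuse strongly approximable current with continuous potentials satisfies $T\wedge T=0$ \cite{isect}, and for smooth currents this equation produces a foliation \cite{bk}. But the criterion is false in general: there are non laminar solutions of $T\wedge T=0$ in the bidisk, with potentials of class $C^{1,\alpha}$ for every $\alpha<1$ \cite{wermer}.

We show that on a compact surface the criterion is true, with no regularity assumption at all. We say that $T$ is {\sl diffuse} if it gives no mass to curves, and denote its cohomology class by $\set{T}$.

\begin{thm}\label{thm_main}
Let $T$ be a diffuse positive closed $(1,1)$ current on a compact complex surface $X$. If $\set{T}^2=0$, then $T$ is laminar and strongly approximable.
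\end{thm}

Thus, for a current with continuous potentials on a compact surface, being a strongly approximable laminar current is {\sl equivalent} to $T\wedge T=0$, and depends only on the cohomology class. The theorem contains the laminarity of the Green currents of surface automorphisms, proved by Cantat \cite{ca} in the projective case. It also applies to the diffuse currents among the limit currents of random dynamics \cite{cd}, the canonical currents of Filip and Tosatti \cite{ft}, and the rigid currents on K3 surfaces of Sibony, Soldatenkov and Verbitsky \cite{ssv}. The last ones may live on surfaces with no curves and no automorphisms.

On $\pd$ a nonzero positive closed current has positive self-intersection, and one has to take singularities into account. Let $\nu_p$ be the Lelong number of $T$ at $p$, where $p$ runs over the points of $X$ and all infinitely near points (see \S\ref{sec_prel}). For a diffuse current one always has $\sum\nu_p^2\leq\set{T}^2$, so Theorem \ref{thm_main} is a special case of the following.

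\begin{thm}\label{thm_lelong}
Let $T$ be a diffuse positive closed $(1,1)$ current on a compact complex surface. Assume that
\begin{equation}\label{eq_noether}
\sum_p\nu_p^2=\set{T}^2\quad\text{and}\quad\sum_p\nu_p<\infty.
\end{equation}
Then $T$ is laminar and strongly approximable.
\end{thm}

The first condition is the relation satisfied by the base multiplicities of a pencil of curves, so $T$ may be thought of as a transcendental pencil. Both structure properties of \cite[Theorem 1.1]{struct} hold for these currents. The proof of non self-intersection given there relies only on the $O(r^2)$ estimate. The proof of analytic continuation is global, and a local version is asked for in \cite[Remark 2.6]{struct}; we give one in Proposition \ref{prop_cont}.

On a K3 surface, a nonzero rational nef class of square zero defines an elliptic fibration. Our last result is a counterpart of this fact for irrational classes.

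\begin{thm}\label{thm_k3}
Let $X$ be a K3 surface and $\eta\in H^{1,1}(X,\rr)$ a nonzero nef class with $\eta^2=0$. Then $\eta$ contains a strongly approximable laminar current, almost every disk of which has a nonempty open subset lying on an entire curve. If $\eta\cdot C>0$ for every compact curve $C$, almost all these entire curves are Zariski dense.
\end{thm}

It follows that every K3 surface contains a Zariski dense entire curve (Corollary \ref{cor_dense}), as predicted by Campana \cite{campana}. Buzzard and Lu \cite{bl} obtained such curves on elliptic and Kummer surfaces, from dominant maps $\cd\cv X$. The curves of Theorem \ref{thm_k3} are of a different nature: they are leaves of a closed current with prescribed class.\\

The idea behind Theorem \ref{thm_main} is easiest to see when $X$ is projective and $\set{T}$ is a real combination of divisor classes. Then $nT$ can be approximated by smooth curves whose classes stay at bounded distance from $n\set{T}$. Since $\set{T}^2=0$, adjunction shows that their genus is $O(n)$, which is the growth required in \cite{lamin}. In general there are no such curves. We use instead the zeros of random holomorphic functions in local weighted Bergman spaces. These curves do not match from one chart to another, but their expected curvatures still add up to $n^2\set{T}^2$, up to an error $O(n)$. The Bergman approximation and its gluing come from Demailly \cite{reg}, and approximation of currents by random zero sets goes back to Shiffman and Zelditch \cite{sz}.

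The paper is organized as follows. Section \ref{sec_prel} collects definitions and standard facts. In \S\ref{sec_curv} we study local limits of curves with bounded curvature. In \S\ref{sec_bergman} we compute intersection numbers from Bergman kernels, and Theorem \ref{thm_lelong} is proved in \S\ref{sec_random}. Section \ref{sec_k3} is devoted to K3 surfaces.

\section{Preliminaries}\label{sec_prel}

We normalize $dd^c$ so that $dd^c\log\abs{f}=[f=0]$. Curves are reduced, and $\m_U$ denotes mass in the open set $U$.

\subsection*{Laminar currents} A current is {\sl uniformly laminar} if it is locally an integral of disjoint holomorphic graphs against a positive measure.

\begin{defi}\label{def_sa}
A positive current $T$ in $\om$ is laminar if it is the increasing limit of currents $T^i$, where $T^i$ is uniformly laminar in an open set $\om^i\subset\om$ whose boundary is not charged by $T$.

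A closed laminar current $T$ in $\om\subset\cd$ is strongly approximable if for every $\om'\Subset\om$ there is a constant $C$ with the following property. For every subdivision $\qq$ of $\cd$ into cubes of small side $r$, whose faces are not charged by $T$, there are currents $T_Q\leq T$, uniformly laminar in $Q\in\qq$, such that
\begin{equation}\label{eq_mass}
\sum_{Q\cap\om'\neq\emptyset}\m_Q(T-T_Q)\leq Cr^2.
\end{equation}
On a surface we require this in a family of charts covering it.
\end{defi}

We follow the terminology of \cite{icm}. In \cite{struct} the definition is phrased with approximating curves, and \eqref{eq_mass} is Proposition 2.7. A current on a compact surface which is laminar in each chart is laminar: cut the surface into finitely many pieces, each lying in a chart and having uncharged boundary.

\subsection*{Infinitely near points} Let $T$ be a diffuse positive closed current on $X$, and $\pi:X'\cv X$ a finite sequence of point blow-ups. The strict transform $T'$ is $\pi^*T$ minus its part on the exceptional curves, and it is diffuse. For $p\in X'$ we put $\nu_p=\nu(T',p)$. Points of two models are identified if the models are isomorphic near them. Let $P$ be the set of centers of $\pi$, and $E_p$ the total transform in $X'$ of the exceptional curve over $p\in P$. Then
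\begin{equation}\label{eq_blowup}
\pi^*T=T'+\sum_{p\in P}\nu_p[E_p],\qquad K_{X'/X}=\sum_{p\in P}E_p,\qquad E_p\cdot E_q=-\delta_{pq}.
\end{equation}
In particular $\set{T'}\cdot E_p=\nu_p$ and $\set{T'}^2=\set{T}^2-\sum_P\nu_p^2$.

\subsection*{Pluripotential theory} Let $u$, $v$ be quasi-plurisubharmonic functions, locally bounded outside a finite set. Then $u$ is locally integrable with respect to $dd^cv$, the product $dd^cu\wedge dd^cv$ is well defined and symmetric, and for a test function $\chi$
\begin{equation}\label{eq_parts}
\int\chi\, dd^cu\wedge dd^cv=\int u\, dd^cv\wedge dd^c\chi
\end{equation}
(see \cite[III.4]{book}). We also need the following facts about Bergman spaces, for which we refer to \cite[\S3]{reg} and \cite{methods}.

\begin{prop}\label{prop_demailly}
Let $\varphi$ be plurisubharmonic near the closure of a ball $B\subset\cd$. Let $(f_j)$ be an orthonormal basis of the space of holomorphic functions on $B$ with $\int_B\abs{f}^2e^{-2n\varphi}<\infty$, and put $u_n=\frac12\log\sum\abs{f_j}^2$. Then $u_n/n\cv\varphi$ in $L^1_{\rm loc}$. The $f_j$ generate the coherent ideal $\ii(n\varphi)$ of germs $f$ such that $\abs{f}^2e^{-2n\varphi}$ is integrable, and $\sum\abs{f_j}^2$ is locally comparable to a finite partial sum.
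\end{prop}

If $dd^c\varphi$ is diffuse, the zero set of $\ii(n\varphi)$ is discrete. Indeed by Skoda's theorem it lies in the set where the Lelong number is at least $1/n$, and by Siu's theorem this set is analytic and contains no curve.

\section{Limits of curves with bounded curvature}\label{sec_curv}

This section is local. Let $C$ be a curve in an open set $\om\subset\cd$, with the induced Euclidean metric, and let $-k^2$ be its Gaussian curvature. On a graph $w=g(z)$ we have $k^2=2\abs{g''}^2(1+\abs{g'}^2)^{-3}$. So if $f$ is a reduced equation of $C$, then on the regular part
\begin{equation}\label{eq_gauss}
k^2dA=2\pi\, dd^c\log\abs{df}.
\end{equation}
We define
$$\kappa(C)=\int_{C_{\rm reg}}k^2dA+\sum_{x\in C_{\rm sing}}\mult_x(C).$$

\begin{thm}\label{thm_curv}
Let $C_n$ be curves in $\om$, and $d_n>0$. If $d_n^{-1}[C_n]\cv T$ and $\kappa(C_n)=O(d_n)$, then $T$ is laminar and strongly approximable.
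\end{thm}

For smooth curves, laminarity under a curvature bound is due to de Th\'elin \cite{dt2}. What we need in addition is the rate \eqref{eq_mass}.

Distances on $C$ are measured along its normalization, and $B_C(x,R)$ is the corresponding ball. We use repeatedly the following fact, obtained by continuing a graph along radii. If $B_C(x,R)$ is relatively compact in $\om$, contains no singular point, and $k\leq1/R$ on it, then in unitary coordinates centered at $x$ it contains a graph
\begin{equation}\label{eq_graph}
w=g(z),\quad\abs{z}<R/10,\qquad\text{with } g(0)=g'(0)=0\text{ and }\abs{g''}\leq1/R.
\end{equation}
Consider the points $x\in C$ at distance more than $10R$ from $\fr\om$. We call $x$ {\sl $R$-good} if $B_C(x,R)$ contains no singular point and $k\leq 1/R$ on it, and {\sl $R$-bad} otherwise.

\begin{lem}\label{lem_bad}
The area of the set of $R$-bad points is at most $cR^2\kappa(C)$, where $c$ is universal.
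\end{lem}

\begin{pf} Let $S_0$ be the set of points of the normalization lying over $C_{\rm sing}$. Let $H$ be the set of points where $k>1/R$ which are at distance at least $2R$ from $S_0$ and at least $9R$ from $\fr\om$.

We first show that $\int_{B_C(y,R)}k^2dA\geq\e_0$ for $y\in H$, with $\e_0>0$ universal. This is the point selection argument of \cite{cs}. Let $y'$ maximize $(R-d(y,\cdot))k$ on $B_C(y,R)$, and put $\rho=R-d(y,y')$ and $R'=1/(2k(y'))$. Then $R'\leq\rho/2$, and $k\leq 1/R'$ on $B_C(y',\rho/2)$. So we have a graph \eqref{eq_graph} at $y'$ with $R'$ in place of $R$. The mean value inequality for $\abs{g''}^2$ gives the claim.

Let $S_1$ be a maximal $2R$-separated subset of $H$. Then $\#S_1\leq\kappa(C)/\e_0$, and every bad point is within distance $3R$ of $S=S_0\cup S_1$.

Around each point of $S$ remove a small disk, round in a local coordinate of the normalization. Its boundary has positive geodesic curvature $k_g$. As the disk shrinks, the length of the boundary tends to $0$ and $\int k_g$ tends to $2\pi$ times the multiplicity of the branch. A bad point outside these disks is joined to their union by a minimizing geodesic, normal to the boundary and of length $\ell\leq3R$. Along such a geodesic the Jacobian $J$ of the normal exponential map is nonnegative and satisfies $J''=k^2J$, $J(0)=1$, $J'(0)=k_g$. Hence
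$$\int_0^\ell J\leq\ell+\frac{\ell^2}{2}\Big(k_g+\int_0^\ell k^2J\Big).$$
Minimizing geodesics with distinct origins are disjoint except at their endpoints. Integrating over the boundary circles and shrinking the disks, we bound the area of the bad set by $\frac92R^2\big(2\pi\#S_1+2\pi\kappa(C)\big)$.
\end{pf}

\noindent{\bf Proof of Theorem \ref{thm_curv}:} Let $B$ be a ball of radius $r$, at distance more than $1000r$ from $\fr\om$, and $2B$ the concentric ball of radius $2r$. For each $100r$-good point $x\in C_n\cap B$, let $\Gamma$ be the intersection with $2B$ of the graph \eqref{eq_graph} at $x$. On this graph the squared distance to the center of $B$ is a convex function of $z$. So $\Gamma$ is a graph over a convex domain, which contains $\set{\abs{z}<r/2}$ and is contained in $\set{\abs{z}<3r}$. Since $\Gamma$ avoids the singular points of $C_n$, it is a connected component of $C_n\cap2B$.

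Let $\mathcal{G}(B,n)$ be the set of these disks. They are disjoint, there are $O(d_n)$ of them, and by \eqref{eq_graph} they lie in a fixed compact family of smooth closed curves of $2B$.

Fix a countable family of such balls, containing all those with rational center and radius. After a diagonal extraction, for each of them
$$\frac1{d_n}\sum_{\Gamma\in\mathcal{G}(B,n)}\delta_\Gamma\longrightarrow\mu_B.$$
We put $T_B=\int[\Gamma]\,d\mu_B(\Gamma)$, so that $T_B\leq T$ in $2B$. The members of the sets $\supp\mu_B$ will be called the {\sl disks of $T$}.

Two disks of $T$ coincide near any common point. Otherwise they would have an isolated intersection point. It would persist for nearby disks of $C_n$ and give a singular point of $C_n$ on these disks. In particular $\supp\mu_B$ is a compact family of disjoint smooth curves, and $T_B$ is uniformly laminar in $2B$.

The points of $C_n\cap B$ lying on no disk of $\mathcal{G}(B,n)$ are $100r$-bad. So Lemma \ref{lem_bad} gives, for every subfamily of balls of radius $r$ covering each point at most $N$ times,
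\begin{equation}\label{eq_balls}
\sum_B\m_B(T-T_B)\leq CNr^2,
\end{equation}
where $C$ depends only on $\sup\kappa(C_n)/d_n$.

Given a subdivision $\qq$ as in Definition \ref{def_sa}, include in the family the balls circumscribed to its cubes, and let $T_Q$ be the restriction to $Q$ of the corresponding $T_B$. Then \eqref{eq_mass} follows from \eqref{eq_balls}.

Finally, do this for a nested sequence of dyadic subdivisions with uncharged faces. If $B$ has radius $r$, the points of a disk of $\mathcal{G}(B,n)$ are within distance $4r$ of a $100r$-good point, so they are $50r$-good. Hence the currents $\sum_QT_Q$ increase from one subdivision to the next. They converge to $T$ by \eqref{eq_mass}, and $T$ is laminar. \hfill$\square$\\

We turn to analytic continuation. Let $\reg$ be the union of the disks of $T$. It is a Borel set carrying $T$, and each $x\in\reg$ lies on a well defined germ of disk.

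\begin{prop}\label{prop_cont}
Let $T$ be as in Theorem \ref{thm_curv}. Let $(\Gamma_a)_{a\in A}$ be a continuous family of distinct irreducible curves in an open set $\om'\Subset\om$, where $A$ is a $\sigma$-compact metric space. Let $\reg_A$ be the set of $x\in\reg\cap\om'$ whose germ of disk is contained in some $\Gamma_a$. Then there is a positive measure $\mu$ on $A$ such that
$$\mathbf{1}_{\reg_A}T=\int_A[\Gamma_a]\,d\mu(a).$$
\end{prop}

When the $\Gamma_a$ are the plaques of a flow box, this says that the restriction of $T$ to an embedded lamination is uniformly laminar.\\

\begin{pf} Let $g$ be a bounded Borel function on $\reg\cap\om'$ which is locally constant along the disks of $T$. We claim that $gT$ is closed; the argument is taken from \cite[Theorem 5.7]{struct}. Let $\phi$ be a test 1-form. Cover its support by rational balls of radius $r$ with bounded overlap, and take a subordinate partition of unity $(\theta_B)$ with $\abs{d\theta_B}=O(1/r)$. Each $gT_B$ is closed in $B$, so by \eqref{eq_balls}
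$$\langle gT,d\phi\rangle=\sum_B\langle g(T-T_B),d(\theta_B\phi)\rangle=O(r).$$
Letting $r\cv0$ proves the claim.

For $x\in\reg_A$ let $a(x)$ be the parameter of the curve containing the germ at $x$. The graph of $x\mapsto a(x)$ is $\sigma$-compact, so this map is Borel. Disintegration gives $\mathbf{1}_{\reg_A}T=\int T_a\,d\mu(a)$, where $T_a$ is a positive current carried by $\Gamma_a$. Apply the claim to $g=\mathbf{1}_{\reg_A}\cdot h\circ a$, with $h$ an arbitrary bounded Borel function on $A$. We get $\langle T_a,d\phi\rangle=0$ for almost every $a$. Letting $\phi$ run over a countable dense set, we see that almost every $T_a$ is closed, hence a multiple of $[\Gamma_a]$.
\end{pf}

\section{Bergman kernels and self-intersection}\label{sec_bergman}

In this section and the next, $T$ is a diffuse positive closed current on a compact complex surface $X$, and $\omega$ is a Hermitian form. Implicit constants do not depend on the integer $n\geq1$, which we mostly omit from the notation.

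Choose finitely many coordinate balls $B_a(3)$ of radius 3, relatively compact in their charts, such that the balls $B_a(1)$ cover $X$. Write $T=dd^c\varphi_a$ near $\overline{B_a(3)}$. Let $0\leq w_a\leq1$ be a smooth function, equal to 1 on $B_a(1)$ and compactly supported in $B_a(2)$. Put
$$\chi_a=w_a\Big/\sum_bw_b,\qquad\rho_a=\sum_b\chi_b(\varphi_a-\varphi_b).$$
The functions $\rho_a$ are smooth and $\rho_a-\rho_b=\varphi_a-\varphi_b$. So $\theta=dd^c\rho_a$ is a global smooth form in the class $\set{T}$.

Let $\hh_a$ be the Hilbert space of holomorphic functions on $B_a(3)$ with $\int\abs{f}^2e^{-2n\varphi_a}<\infty$, and $(f_j)_{j\geq0}$ an orthonormal basis. We introduce two plurisubharmonic functions, independent of the basis:
$$u_a=\frac12\log\sum_j\abs{f_j}^2,\qquad v_a=\frac12\log\sum_{j<l}\abs{f_j\,df_l-f_l\,df_j}^2.$$
The ideals $\ii(n\varphi_a)$ define a global ideal $\ii$, with finite zero set $F$. For $x\notin F$, we may choose the basis so that $f_j(x)=0$ for $j\geq1$. This shows that
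\begin{equation}\label{eq_extremal}
e^{2u_a(x)}=\sup_{\norm{f}\leq1}\abs{f(x)}^2,\qquad
e^{2(v_a-u_a)(x)}=\sum_{j\geq1}\abs{df_j(x)}^2=\sum_{i=1}^2\ \sup_{\norm{f}\leq1,\,f(x)=0}\abs{\fr_if(x)}^2.
\end{equation}
Testing with $(z_1-z_1(x))f_0$ gives $v_a\geq2u_a-O(1)$. In particular $u_a$ and $v_a$ are smooth outside $F$. The Cauchy estimates give $v_a\leq O(n)$ on compact sets. With Proposition \ref{prop_demailly}, it follows that $u_a/n$ and $v_a/n$ are bounded in $L^1_{\rm loc}$. Hence $dd^cu_a$ and $dd^cv_a$ have mass $O(n)$ on compact subsets of $B_a(3)$.

\begin{lem}\label{lem_compare}
On $\big(B_a(2)\cap B_b(2)\big)\setminus F$ we have, uniformly,
$$u_a-u_b=n(\rho_a-\rho_b)+O(1),\qquad v_a-v_b=2n(\rho_a-\rho_b)+O(1).$$
\end{lem}

\begin{pf} Let $x$ be a point of this set, and $W\subset B_a(3)\cap B_b(3)$ a ball of fixed radius centered at $x$. On $W$ write $\varphi_a-\varphi_b={\rm Re}\,h$, with $h$ holomorphic. Let $\xi$ be a cut-off function in $W$, equal to 1 on $\frac12W$. Given $f\in\hh_b$, solve $\overline\fr g=e^{nh}f\,\overline\fr\xi$ in $B_a(3)$ by H\"ormander's theorem, with the weight $2n\varphi_a+6\log\abs{\cdot-x}$. Since $\overline\fr\xi$ is supported at a fixed distance from $x$, we get
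$$\int_{B_a(3)}\abs{g}^2e^{-2n\varphi_a}\abs{\cdot-x}^{-6}\leq C\norm{f}^2_{\hh_b},$$
with $C$ independent of $n$ and $x$. Near $x$ the function $g$ is holomorphic, and this estimate forces it to vanish to order 2.

Thus $\xi e^{nh}f-g$ belongs to $\hh_a$, has norm $O(\norm{f})$, and has the same 1-jet at $x$ as $e^{nh}f$. If $f(x)=0$, its differential at $x$ is $e^{nh(x)}df(x)$. Exchanging $a$ and $b$ and using \eqref{eq_extremal}, we see that both $u_a-u_b$ and $(v_a-u_a)-(v_b-u_b)$ are equal to $n\,{\rm Re}\,h(x)+O(1)$ at $x$.
\end{pf}

The next proposition replaces the adjunction formula.

\begin{prop}\label{prop_inter}
We have
\begin{align}
\sum_a\int\chi_a\,dd^cu_a\wedge dd^cu_a&=n^2\set{T}^2+O(n),\label{eq_uu}\\
\sum_a\int\chi_a\,dd^cu_a\wedge dd^cv_a&=2n^2\set{T}^2+O(n).\label{eq_uv}
\end{align}
\end{prop}

\begin{pf} Let $A$ be a constant larger than the error terms of Lemma \ref{lem_compare}. Define
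$$U(x)=\max_{a:\,x\in B_a(2)}(u_a-n\rho_a+Aw_a)(x),\qquad V(x)=\max_{a:\,x\in B_a(2)}(v_a-2n\rho_a+Aw_a)(x).$$
Near a point of $\fr B_a(2)$, the term of index $a$ is dominated by that of any index $b$ such that $B_b(1)$ contains the point. So $U$ and $V$ are quasi-plurisubharmonic on $X$, continuous outside $F$, and
\begin{equation}\label{eq_lower}
n\theta+dd^cU\geq-C\omega,\qquad2n\theta+dd^cV\geq-C\omega.
\end{equation}
These two currents have mass $O(n)$, because $U/n$ and $V/n$ are bounded in $L^1$. By Stokes' theorem their product has integral $2n^2\set{T}^2$.

On $B_a(2)$ they have potentials $u=n\rho_a+U$ and $v=2n\rho_a+V$, and $u-u_a$, $v-v_a$ are $O(1)$. By \eqref{eq_parts},
$$\int\chi_a\big(dd^cu\wedge dd^cv-dd^cu_a\wedge dd^cv_a\big)=\int\big((u-u_a)\,dd^cv+(v-v_a)\,dd^cu_a\big)\wedge dd^c\chi_a=O(n).$$
Summing over $a$ gives \eqref{eq_uv}. The proof of \eqref{eq_uu} is identical.
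\end{pf}

We recover in passing some standard inequalities \cite{reg}. Letting $n\cv\infty$ in \eqref{eq_uu} gives $\set{T}^2\geq0$. Restricting \eqref{eq_lower} to a compact curve $E$ gives $\set{T}\cdot E\geq0$. Both apply to the strict transforms of $T$. In particular $\sum\nu_p^2\leq\set{T}^2$.

It remains to study the base points. This step is empty when $\set{T}^2=0$, since then $F=\emptyset$. Let $\pi:X'\cv X$ be a sequence of blow-ups such that $\ii\cdot\mathcal{O}_{X'}=\mathcal{O}(-D)$, and write $D=\sum m_pE_p$. The $m_p$ are nonnegative integers, the base multiplicities of $\ii$. They are unchanged by further blow-ups, if we put $m_p=0$ at all other points.

\begin{lem}\label{lem_base}
If $T$ satisfies \eqref{eq_noether}, then $\sum m_p=O(n)$ and $\sum m_p^2=n^2\set{T}^2+O(n)$.
\end{lem}

\begin{pf} Write $\tau=\set{T}^2$. The mass of $(dd^cu_a)^2$ at $x\in F$ is the multiplicity of the ideal $\ii_x$, that is, the sum of the $m_p^2$ over the points $p$ equal or infinitely near to $x$. So \eqref{eq_uu} gives
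\begin{equation}\label{eq_m1}
\sum m_p^2\leq n^2\tau+O(n).
\end{equation}

Let $E$ be an irreducible exceptional curve of $\pi$, with coefficient $k_E\geq1$ in $K_{X'/X}$ and $\nu_E$ in $\pi^*T$. If $f$ is a germ of $\ii$, integrability of $\abs{f}^2e^{-2n\varphi_a}$ implies, by a change of variables, that $\ord_Ef+k_E+1>n\nu_E$. Hence $\ord_ED+2k_E\geq n\nu_E$, which by \eqref{eq_blowup} means that the divisor $\sum_P(m_p+2-n\nu_p)E_p$ is effective. Its intersection with $\set{T'}$ is therefore nonnegative:
$$\sum_{p\in P}\nu_p(m_p+2-n\nu_p)\geq0.$$
We may enlarge $P$ at will, so \eqref{eq_noether} gives
\begin{equation}\label{eq_m2}
\sum m_p\nu_p\geq n\tau-O(1).
\end{equation}

Expanding the square and using \eqref{eq_m1} and \eqref{eq_m2}, we obtain
$$0\leq\sum(m_p-n\nu_p)^2\leq\sum m_p^2-n^2\tau+O(n)\leq O(n).$$
This proves the second assertion. If $m_p>2n\nu_p$, then $m_p\leq m_p^2\leq4(m_p-n\nu_p)^2$. Hence
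$\sum m_p\leq2n\sum\nu_p+4\sum(m_p-n\nu_p)^2=O(n)$.
\end{pf}

\section{Random curves and laminarity}\label{sec_random}

In view of Theorem \ref{thm_curv}, the following statement implies Theorem \ref{thm_lelong}, hence also Theorem \ref{thm_main}.

\begin{thm}\label{thm_random}
Assume that $T$ satisfies \eqref{eq_noether}. Then in each ball $B_a(1)$ there are curves $C_n$ such that $\frac1n[C_n]\cv T$ and $\kappa(C_n)=O(n)$.
\end{thm}

Let $(g_j)$ be independent standard complex Gaussian variables. The series $f=\sum g_jf_j$ converges almost surely, locally uniformly in $B_a(3)$. Let $Z_a$ be its zero set.

Where some $f_j$ does not vanish, $Z_a$ is the level set $\set{h=-g_j}$ of the holomorphic function $h=(f-g_jf_j)/f_j$, which is independent of $g_j$. By Sard's theorem, almost surely $df\neq0$ on $Z_a\setminus F$. So $f$ is a reduced equation of $Z_a$, and the singular points lie in $F$.

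Almost surely, too, $f\circ\pi$ has the same order as $D$ along every exceptional curve over $B_a(3)$, because its leading coefficient at a given point of that curve is a nondegenerate Gaussian variable. So the strict transform of $Z_a$ has multiplicity $m_p$ at each center $p$ of $\pi$ over $B_a(3)$.

\begin{lem}\label{lem_kac}
We have
$$\ee\int_{Z_a}\log\abs{df}\,dd^c\chi_a=\int\chi_a\,dd^cu_a\wedge dd^c(v_a-u_a)+O(n).$$
\end{lem}

\begin{pf} For $x\notin F$, the variable $f(x)$ has density $\pi^{-1}e^{-2u_a(x)}$ at $0$. Let $\zeta_x$ be the covector $df(x)$ conditioned on $f(x)=0$. In the basis used for \eqref{eq_extremal}, $\zeta_x=\sum_{j\geq1}g_j\,df_j(x)$. Putting $\sigma=e^{v_a-u_a}$, we get
$$\ee\abs{\zeta_x}^2=\sigma^2,\qquad\ee\abs{\zeta_x}^4\leq2\sigma^4,\qquad dd^cu_a=\frac{e^{-2u_a}}{\pi}\,\ee\Big(\frac i2\zeta_x\wedge\overline{\zeta_x}\Big).$$
The coarea formula for the functions $h$ above gives the Kac--Rice formula: for a test form $\beta$ and a function $\Phi$ of a point and a covector,
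$$\ee\int_{Z_a}\Phi(x,df)\,\beta=\int\frac{e^{-2u_a}}{\pi}\,\ee\Big(\Phi(x,\zeta_x)\,\frac i2\zeta_x\wedge\overline{\zeta_x}\Big)\wedge\beta.$$
It is valid as soon as the right hand side converges absolutely.

Take $\beta=dd^c\chi_a$ and split $\log\abs{df}=\log\sigma+\log(\abs{df}/\sigma)$. The first term contributes $\int(v_a-u_a)\,dd^cu_a\wedge dd^c\chi_a$. This integral converges absolutely, and by \eqref{eq_parts} it is the main term of the lemma. For the second term, the inequality $t^2\abs{\log t}\leq1+t^4$ gives
$$\ee\big(\abs{\zeta_x}^2\,\big\vert\log(\abs{\zeta_x}/\sigma)\big\vert\big)\leq3\sigma^2.$$
Since $e^{-2u_a}\sigma^2$ is a constant multiple of the trace of $dd^cu_a$, this term contributes $O(n)$.
\end{pf}

\noindent{\bf Proof of Theorem \ref{thm_random}:} On the normalization of $Z_a$ the function $\log\abs{df}$ is subharmonic. By \eqref{eq_gauss}, its $dd^c$ is the sum of $\frac1{2\pi}k^2dA$ and of point masses over the singular points. The partial derivatives of $f$ lie in the conductor of the curve. By Noether's formula, the degree of the conductor at $x$ is the sum of the numbers $m(m-1)$, where $m$ runs over the multiplicities of the curve at $x$ and at all infinitely near points. So the total point mass over $x\in F$ is at least
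$$\delta(x):=\sum m_p(m_p-1),$$
the sum being over the points $p$ equal or infinitely near to $x$. Therefore
$$\frac1{2\pi}\int_{Z_a}\chi_ak^2dA\leq\int_{Z_a}\log\abs{df}\,dd^c\chi_a-\sum_{x\in F}\chi_a(x)\delta(x).$$
Take expectations and sum over $a$. Lemma \ref{lem_kac}, Proposition \ref{prop_inter} and Lemma \ref{lem_base} give
$$\frac1{2\pi}\sum_a\ee\int_{Z_a}\chi_ak^2dA\leq n^2\set{T}^2-\sum_pm_p(m_p-1)+O(n)=O(n).$$
All the terms on the left are nonnegative, so each of them is $O(n)$.

For $x\notin F$, the variable $e^{-u_a(x)}f(x)$ is a standard Gaussian. So the expected norm of $\log\abs{f}-u_a$ in $L^1(B_a(2))$ is a constant. By Markov's inequality, for each $n$ we can choose $f$, with the almost sure properties listed above, such that this norm is $O(1)$ and $\int_{Z_a}\chi_ak^2dA=O(n)$.

Let $C_n=Z_a\cap B_a(1)$. By Proposition \ref{prop_demailly}, $\frac1n\log\abs{f}\cv\varphi_a$ in $L^1(B_a(2))$, so $\frac1n[C_n]\cv T$. The function $\chi_a$ is bounded below on $B_a(1)$, and the multiplicities of the singular points of $C_n$ add up to at most $\sum m_p=O(n)$. Hence $\kappa(C_n)=O(n)$. \hfill$\square$

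\begin{cor}\label{cor_nef}
Let $T$ be a positive closed $(1,1)$ current on a compact complex surface $X$. Its diffuse part $T_0$ is laminar and strongly approximable in each of the following cases:
\begin{enumerate}
\item $X$ is K\"ahler and $\set{T}$ is nef, with $\set{T}^2=0$;
\item the first Betti number of $X$ is odd.
\end{enumerate}
\end{cor}

\begin{pf} By Siu's decomposition $T_0$ and $T-T_0$ are positive and closed, and we know that $\set{T_0}^2\geq0$. In the first case $\set{T}\cdot\set{T_0}$ and $\set{T}\cdot\set{T-T_0}$ are nonnegative with sum zero, so $\set{T_0}^2\leq0$ by the Hodge index theorem. In the second case the intersection form is negative on real $(1,1)$ classes \cite[IV.2]{bhpv}. So Theorem \ref{thm_main} applies.
\end{pf}

\begin{rmk}\normalfont
Here is a non dynamical example on $\pd$. Blow up $s\geq10$ very general points, let $H$ be the class of a line, and put $\eta=H-s^{-1/2}\sum E_i$. Then $\eta^2=0$. Nagata's conjecture, a proof of which is given in the preprint \cite{nagata}, says that $\eta$ is positive on every curve. Granting this, $\eta$ is nef, so it contains a positive closed current, and this current is diffuse. Its image in $\pd$ is a laminar current of mass 1 with Lelong number $s^{-1/2}$ at each of the $s$ points.
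\end{rmk}

\section{Entire curves on K3 surfaces}\label{sec_k3}

In this section we prove Theorem \ref{thm_k3}. The curves of \S\ref{sec_random} are local, and say nothing about the conformal type of the leaves. We use instead elliptic curves on nearby surfaces. Such deformations are a known tool for studying the Kobayashi pseudometric \cite{klv}. The results of \S\ref{sec_curv} are local, so they allow us to follow these curves in the limit, although the surface varies.

To continue a limit disk to an entire curve we need a counting lemma. It is a version for measures of a lemma of Benjamini and Schramm \cite{bs}, and we use it in the spirit of Duval's form of Brody's lemma \cite{duval}.

\begin{lem}\label{lem_bs}
For $0<\delta<1$ there is a constant $c(\delta)$ with the following property. Let $\lambda$ be a finite positive measure on $\cc$, let $D(z_i,r_i)$ be disjoint disks, and let $s>0$. Then at most $c(\delta)\lambda(\cc)/s$ indices $i$ satisfy
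\begin{equation}\label{eq_supported}
\lambda\big(D(z_i,r_i/\delta)\setminus D(p,\delta r_i)\big)\geq s\quad\text{for every }p\in\cc.
\end{equation}
\end{lem}

\begin{pf} There are finitely many systems of dyadic squares such that every disk is contained in a square of comparable size from one of them. Attach to $i$ such a square $S\supset D(z_i,r_i/\delta)$. Since the disks $D(z_i,r_i)$ are disjoint, the number of indices attached to a given square is bounded in terms of $\delta$.

Call {\sl children} of $S$ its dyadic subsquares $l$ generations below, where $l=l(\delta)$ is so large that they have diameter less than $\delta r_i$. If $i$ satisfies \eqref{eq_supported}, then $\lambda(S\setminus S')\geq s$ for every child $S'$.

For any square put $\phi(S)=\max(\lambda(S)-s/2,0)$ and $\Delta(S)=\phi(S)-\sum\phi(S')$, the sum being over the children. Then $\Delta(S)\geq0$. If $\lambda(S\setminus S')\geq s$ for all children, then $\Delta(S)\geq s/2$: this is immediate in each of the cases where no child, exactly one child, or at least two children have mass more than $s/2$. Within one system, the sum of $\Delta(S)$ over the generations in a given class modulo $l$ telescopes, and is at most $\lambda(\cc)$. So each system contains at most $2l\lambda(\cc)/s$ such squares.
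\end{pf}

\noindent{\bf Proof of Theorem \ref{thm_k3}:} We refer to \cite{huy} for the standard facts on K3 surfaces used below.\\

\noindent{\sl Step 1: the current.} Rational isotropic lines are dense in the isotropic cone of $H^2(X,\rr)$. So there are primitive vectors $e_n\in H^2(X,\zz)$ and numbers $d_n>0$ such that $e_n^2=0$ and $e_n/d_n\cv\eta$.

Let $\mathcal{X}$ be the total space of the local universal deformation of $X$, with a continuous family of K\"ahler forms on the fibers. Its base is an open subset of the period quadric. The hyperplane $\eta^\perp$ meets the quadric transversally at the period of $X$, so $e_n^\perp$ meets it nearby. A very general point of this intersection is orthogonal to no integral class outside $\zz e_n$. We obtain fibers $X_n\cv X$ with ${\rm Pic}(X_n)=\zz e_n$.

For large $n$ the class $e_n$ has positive degree, so $h^0(X_n,e_n)\geq2$ by Riemann--Roch. The members of $\abs{e_n}$ are reduced and irreducible because $e_n$ generates the Picard group, and they are disjoint because $e_n^2=0$. A general member $C_n$ is thus smooth, and has genus 1 by adjunction. Its area is $O(d_n)$. After extraction, $d_n^{-1}[C_n]$ converges to a positive closed current $T$ on $X$, with class $\eta$.

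Lift $C_n$ by its tangent lines to $\mathbb{P}(TX_n)$. On this bundle, the sum of the Chern form of $\mathcal{O}(1)$ and of a large fixed multiple of the K\"ahler form of $X_n$ is positive, uniformly in $n$. The degree of $\mathcal{O}(1)$ on the lift is $-\chi(C_n)=0$. So the lift has area $O(d_n)$.

Cover $X$ by finitely many relatively compact charts of $\mathcal{X}$ in which the family is a product. In such a chart $C_n$ becomes a smooth curve in a fixed open subset of $\cd$. By \eqref{eq_gauss}, $k^2dA$ is a multiple of the pull-back of the Fubini--Study form by the tangent direction. Hence $\kappa(C_n)=O(d_n)$, and $T$ is laminar and strongly approximable by Theorem \ref{thm_curv}. We use the same subsequence in all charts. Then any two disks of $T$ coincide near their common points, for the same reason as in \S\ref{sec_curv}.\\

\noindent{\sl Step 2: the entire curves.} Fix one of the balls $B$ of \S\ref{sec_curv}, and $\e>0$. Let $\psi_n:\cc\cv C_n$ be the universal covering and $\lambda_n$ the pull-back of the area measure. For $\Gamma\in\mathcal{G}(B,n)$, choose a lift of $\Gamma$ to $\cc$. Let $z_\Gamma$ be the point of this lift over a good point defining $\Gamma$, and $r_\Gamma$ the distance from $z_\Gamma$ to the boundary of the lift. The disks $D(z_\Gamma,r_\Gamma)$ and their lattice translates are disjoint.

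Apply Lemma \ref{lem_bs} to the restriction of $\lambda_n$ to a large disk, and let the radius tend to infinity. By periodicity, at most $c(\delta)\area(C_n)/s$ disks $\Gamma\in\mathcal{G}(B,n)$ satisfy \eqref{eq_supported} for $\lambda_n$. We use this with $\delta=2^{-j}$ and $s_j=2^jc(2^{-j})/\e$, for all $j\geq1$. After discarding $O(\e d_n)$ disks, each remaining $\Gamma$ has the following property: for every $j$, the map $t\mapsto\psi_n(z_\Gamma+r_\Gamma t)$ has area at most $s_j$ on $D(0,2^j)$ minus some disk of radius $2^{-j}$.

Outside a set of $\mu_B$-measure $O(\e)$, a disk $\Gamma\in\supp\mu_B$ is the limit, along a subsequence, of remaining disks $\Gamma_n$. Let $\Psi_n$ be the corresponding maps. They send the unit disk into $\Gamma_n$, so they form a normal family there. By Koebe's theorem, applied to the inverse of $\Psi_n$ on $\Gamma_n$, the derivatives $\Psi_n'(0)$ are bounded away from 0. So we may assume that $\Psi_n$ converges on the unit disk to a nonconstant map, which sends a neighborhood of $0$ into $\Gamma$.

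Extract again so that, for each $j$, the centers of the omitted disks converge to some $p_j\in\cc\cup\set{\infty}$. Let $\Sigma$ be the set of $t\in\cc$ having no neighborhood on which the areas of the $\Psi_n$ are bounded. Every $t\in\Sigma$ satisfies $\abs{t-p_j}\leq2^{-j}$ for large $j$. So $\Sigma$ contains at most one point.

Over $\cc\setminus\Sigma$ the graphs of the $\Psi_n$ have locally bounded area, and the maps take values in a compact subset of $\mathcal{X}$. By Bishop's theorem, a subsequence of the graphs converges to an analytic cycle in $(\cc\setminus\Sigma)\times X$, of degree 1 over the first factor. Its non vertical component is the graph of a holomorphic map $\Psi:\cc\setminus\Sigma\cv X$, which extends the limit on the unit disk. Composing with an exponential if $\Sigma\neq\emptyset$, we get an entire curve containing an open subset of $\Gamma$. Since $\e$ is arbitrary, this holds for $\mu_B$-almost every $\Gamma$.\\

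\noindent{\sl Step 3: Zariski density.} If such an entire curve is not Zariski dense, then $\Gamma$ lies in an irreducible compact curve. These curves form a $\sigma$-compact subset $A$ of the cycle space of $X$. Since the germ of disk through a point does not depend on the chart, the proof of Proposition \ref{prop_cont} applies on $X$. It gives $\mathbf{1}_{\reg_A}T=\int_A[C]\,d\mu(C)$. The current $T-\mathbf{1}_{\reg_A}T$ is positive and closed, and $\eta$ is nef, so
$$\int_A(\eta\cdot C)\,d\mu(C)\leq\eta\cdot\set{T}=0.$$
If $\eta$ is positive on all curves, then $\mu=0$. Hence almost no disk of $T$ lies in a compact curve. \hfill$\square$

\begin{cor}\label{cor_dense}
Every K3 surface contains a Zariski dense entire curve.
\end{cor}

\begin{pf} If $X$ has Picard number 20, it is projective and elliptic. By \cite{bl} there is a holomorphic map $\cd\cv X$ of generic rank 2, and we compose it with an entire curve having dense image in $\cd$.

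Otherwise there is a nonzero class $\xi\in H^{1,1}(X,\rr)$ orthogonal to all curves. Let $\alpha$ be a K\"ahler class not proportional to $\xi$. By the Hodge index theorem, the polynomial $t\mapsto(\alpha+t\xi)^2$ has a real root. Let $t_0$ be a root closest to $0$, and $\eta=\alpha+t_0\xi$. All the classes $\alpha+t\xi$ are positive on curves. For $t$ strictly between $0$ and $t_0$ they lie in the positive cone, so they are K\"ahler. Thus $\eta$ is nonzero, nef, of square zero and positive on all curves, and Theorem \ref{thm_k3} applies.
\end{pf}

\begin{rmk}\normalfont
By Corollary \ref{cor_nef}, every diffuse positive closed current in the class $\eta$ is laminar, whereas Theorem \ref{thm_k3} produces entire leaves for one current in $\eta$ only. This makes no difference when $\eta$ contains a single positive closed current, as in the cases treated in \cite{ca, ssv}. We do not know whether the leaves of a current $T$ as in Theorem \ref{thm_main} are always parabolic when $K_X\cdot\set{T}=0$.
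\end{rmk}

\end{document}
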